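\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\mathbf k}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title[Almost-collision motions in the $N$-body problem]{Perihelia reduction through collisions and almost-collision motions in the $N$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{70F10, 70F16, 70H08, 37J40}
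\keywords{Almost-collision orbits; perihelia reduction; regularization; Kolmogorov tori}

\begin{abstract}
We prove that, for every $N\ge4$ and all positive masses, the spatial $N$-body problem has a set of positive measure of bounded, collision-free motions along which the distance between two prescribed bodies has lower limit zero. Such motions were predicted by Marchal, and were obtained for three bodies by F\'ejoz and Zhao. We also find the sharp rate of approach: for almost all of our motions, the distance falls below a non-increasing function $\lambda(t)$ at arbitrarily large times if and only if $\int^\infty\lambda=\infty$.

The proof rests on the fact that Pinzari's perihelia reduction, unlike the reduction of the nodes, remains regular when an ellipse degenerates into a segment. This allows one to replace a body of a quasi-periodic system by a nearly rectilinear binary, and to continue Kolmogorov tori across its collisions.
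\end{abstract}

\maketitle
\tableofcontents

\section{Background and results}

In 1978 C.~Marchal \cite{Mar} made a prediction on the three-body problem, which can be paraphrased as follows.

\begin{quote}\sl
With positive probability, the bodies remain forever at bounded distances and never collide, and yet two of them pass closer to each other than any given distance.
\end{quote}

He called these motions oscillating orbits of the second kind. They are now known as \emph{almost-collision orbits}. Their interest is best seen against Saari's theorem \cite{Saa} that collisions of point masses have probability zero. Wherever the prediction holds, the probability of an impact between bodies of small radius does \emph{not} tend to zero with the radius. The prediction is also related to Alekseev's question \cite{Ale} of whether collision orbits can be dense in an open set.

Quasi-periodic almost-collision orbits were found by Chenciner and Llibre \cite{CL} in the planar restricted problem, and by F\'ejoz \cite{Fe1,Fe2} in the planar three-body problem. Zhao \cite{Zh} proved Marchal's prediction for three bodies in space. These works regularize the collisions of an inner pair and construct invariant tori which meet the collision set. For the restricted problem there are also results on the asymptotic density of collision orbits \cite{GKZ} and on orbits which oscillate to collision \cite{Pas}.

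For four or more bodies, we know of no earlier construction of bounded almost-collision motions of positive measure. The tori of Arnold's planetary theorem \cite{Arn,Fe3,CP} are close to circular motions. Those of Pinzari \cite{Pin} have eccentricities below $0.6627\ldots$ The orbits of Clarke, Fejoz and Guardia \cite{CFG} undergo large changes of eccentricity, but they are not shown to fill a set of positive measure.

There are two obstacles. The first is one of coordinates. The reductions of Jacobi and Deprit refer each ellipse to its angular momentum, and this vanishes at a collision. The second is dynamical. After averaging, the tide exerted on a close pair conserves one component of the angular momentum of the pair. Thus only a null family of the averaged tori meets the collision set, and a perturbation could remove the intersection.

We overcome the first obstacle with the main idea of \cite{Pin}, which is to reduce rotations by means of the \emph{perihelia}. It was introduced there to get coordinates which are regular at co-planar motions, and rectilinear ellipses were excluded. But a rectilinear ellipse still has a perihelion direction. We shall see that the perihelia chart extends across it, and that it is an elliptic equilibrium of the averaged problem. We overcome the second obstacle by keeping track of the small oscillation of the angular momentum that averaging removes. Astronomers know this oscillation as a cause of collisions in triple stars \cite{KD,AMM}.

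We fix the barycentre at the origin, and write $r_{ij}$ for the mutual distances.

\begin{thmA}
Let $N\ge4$ and $m_1,\dots,m_N>0$. The spatial $N$-body problem has an invariant set $\cK$ of positive measure, which meets every negative energy level in a set of positive measure, such that every motion in $\cK$ has the following properties.
\begin{enumerate}
\item[(i)] It is defined and collision-free for all $t\in\R$. All the $r_{ij}$ are bounded, and all of them except $r_{12}$ are bounded away from zero.
\item[(ii)] $\liminf r_{12}(t)=0<\limsup r_{12}(t)$, both as $t\to+\infty$ and as $t\to-\infty$.
\item[(iii)] After a change of time, the positions are quasi-periodic, with $3N-4$ Diophantine frequencies.
\item[(iv)] Its initial condition is a limit of initial conditions which lead to a collision of the bodies $1$ and $2$.
\end{enumerate}
Moreover, if $\lambda:[0,\infty)\to(0,\infty)$ is non-increasing, then almost every motion in $\cK$ satisfies
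\begin{equation}\label{law}
\liminf_{t\to+\infty}\frac{r_{12}(t)}{\lambda(t)}=
\begin{cases}0&\text{if }\int^\infty\lambda=\infty,\\ \infty&\text{if }\int^\infty\lambda<\infty.\end{cases}
\end{equation}
\end{thmA}

We deduce this from a statement in which the other bodies need not have any special arrangement. Let $\kk$ be the vertical unit vector. Let $\cM_N$ be the set of collision-free states whose angular momentum is $G\kk$, with $G>0$. It is an invariant symplectic manifold of dimension $2\nu$, where $\nu=3N-4$, and on it $G$ generates the rotations about $\kk$. We denote the energy by $H$.

\begin{definition}\label{def:torus}
A \emph{Kolmogorov torus} is the image of $\{y=0\}$ under a real-analytic symplectic map from a neighbourhood of $\{0\}\times\T^\nu$ in $\R^\nu\times\T^\nu$ to $\cM_N$, such that in the variables $(y,\varphi)$
\[
G=G_0+y_1,\qquad H=E_0+\omega\cdot y+O(|y|^2),
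\]
where $\omega$ is Diophantine and the mean of $\partial_y^2H(0,\cdot)$ is invertible.

The \emph{tide} at a given body is the matrix
\[
T=\sum_l m_l\,\frac{3q_lq_l^{\mathsf T}-|q_l|^2\,\mathrm{Id}}{|q_l|^5},
\]
where the $q_l$ are the positions of the other bodies relative to it. The tide is \emph{effective} on the torus if $T_{33}$ has non-zero mean and if, at some point of the torus, $T$ is not invariant under the rotations about $\kk$.
\end{definition}

\begin{thmB}
Suppose that a system of $N-1\ge3$ bodies has a Kolmogorov torus on which the tide at one of the bodies is effective. Replace that body by two bodies, with any positive masses $m_1,m_2$ having the same sum as its mass. Then the conclusions of Theorem~A hold for the resulting $N$-body problem.
\end{thmB}

Three comments are in order.

First, by (ii), if the bodies $1$ and $2$ are given any positive radii, every motion of $\cK$ ends in an impact. By (iv), the closure of the set of collision orbits has positive measure. This does not answer Alekseev's question, since we do not claim that the closure has interior points.

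Second, \eqref{law} says that the close encounters occur at distances of order $1/t$, up to logarithmic factors. In particular, the velocities satisfy $\limsup|\dot x_1-\dot x_2|/\sqrt t=\infty$ almost everywhere in $\cK$. We are not aware of such a law even for three bodies. Our proof does not cover $N=3$, because the pericentre of a two-body system does not precess.

Third, to pass from Theorem~B to Theorem~A we need Kolmogorov tori for arbitrary masses. We construct them in Proposition~\ref{prop:split}, going from the outermost body inwards as in \cite{Pin}. They are only a tool here. For three bodies, tori of this hierarchical kind go back to \cite{JM,Zh2}.

\section{Kepler maps and the perihelia reduction at collisions}

Let $m=m_1+m_2$ and $\mu=m_1m_2/m$. Let $x=x_2-x_1$, $r=|x|$, and let $p$ be the momentum conjugate to $x$. The \emph{host} is the system of $N-1$ bodies in which the pair is replaced by a mass $m$ at its barycentre. The Liouville form of the $N$ bodies is $p\cdot dx+\theta'$, where $\theta'$ is that of the host. The angular momentum is $x\times p$ plus that of the host.

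\subsection{A Kepler map with a free parameter}

Let $P$ be a unit vector, the perihelion direction, and let $j\perp P$ with $|j|<1$. For $\Lambda,p_0>0$ and $u\in\T$ put
\[
e=\sqrt{1-|j|^2},\qquad a=\Lambda/p_0,\qquad \rho=1-e\cos u,
\]
\begin{equation}\label{kepler}
x=a\big((\cos u-e)P+\sin u\;j\times P\big),\qquad
p=\frac{p_0}{\rho}\big(-\sin u\;P+\cos u\;j\times P\big).
\end{equation}
The position $x$ is analytic also at $j=0$, where the ellipse is a segment. The use of the eccentric anomaly $u$ as a canonical angle is classical, and it is the basis of \cite{Fe1,Zh}.

\begin{lemma}\label{lem:kepler}
Where $\rho>0$ one has $r=a\rho$, $\;x\times p=\Lambda j$, $\;r(|p|^2+p_0^2)=2\Lambda p_0$, and
\begin{equation}\label{form1}
p\cdot dx=\Lambda\,du-ae\sin u\,dp_0+\Lambda j\cdot(P\times dP)+d(\Lambda e\sin u).
\end{equation}
\end{lemma}

\begin{proof}
The first three identities follow from $|j\times P|^2=1-e^2$ and $P\times(j\times P)=j$. By continuity it is enough to prove \eqref{form1} for $j\neq0$. Suppose first that the directions of $P$ and $j$ are fixed. Then
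\[
p\cdot dx=p_0\big(a(1+e\cos u)\,du+e\sin u\,da+a\sin u\,de\big)=\Lambda\,du+p_0\,d(ae\sin u).
\]
An infinitesimal rotation $\Omega$ of these directions adds $(x\times p)\cdot\Omega$. This equals $\Lambda j\cdot(P\times dP)$, because $dP=\Omega\times P$ and $j\perp P$.
\end{proof}

\subsection{The perihelia chart}

Let $R_1,R_3$ denote the rotations about the first and third axes. Let $z\in\cM_{N-1}$ be a state of the host, with angular momentum $\chi\kk$. For $\kappa\in\T$, $|s|<1/2$, and $\Gamma,W$ small, define $G$, $\vartheta$ and $i,\iota\in(0,\pi)$ by
\[
G=\chi+\Gamma,\qquad \vartheta=\pi-\frac W\chi,\qquad \cos i=\frac{\chi s}{G},\qquad \cos\iota=s .
\]
Then put
\begin{equation}\label{chart}
\begin{gathered}
R=R_3(\kappa)R_1(i)R_3(\vartheta)R_1(\iota)R_3\Big(\frac{sW}{\chi}-\kappa-\pi\Big),\\
P=R_3(\kappa)R_1(i)\kk,\qquad \Lambda j=G\kk-\chi R\kk .
\end{gathered}
\end{equation}
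We place the host in the state $Rz$, and the pair in the state \eqref{kepler}. The total angular momentum is then $G\kk$.

\begin{proposition}\label{prop:chart}
In the frame $R_3(\kappa)R_1(i)$, whose third axis is $P$,
\begin{equation}\label{jcomp}
\Lambda j=\Big(-\chi\sqrt{1-s^2}\,\sin\frac W\chi,\ \ \sqrt{G^2-\chi^2s^2}-\chi\sqrt{1-s^2}\,\cos\frac W\chi,\ \ 0\Big).
\end{equation}
Thus $j\perp P$, and $j=0$ exactly when $\Gamma=W=0$. In that case $R=\mathrm{Id}$. Moreover,
\begin{equation}\label{form2}
\Lambda j\cdot(P\times dP)+\theta'(Rz)=\Gamma\,d\kappa+W\,ds+\theta'(z).
\end{equation}
\end{proposition}

\begin{proof}
In the given frame, $\kk=(0,\sin i,\cos i)$ and $R\kk=(\sin\vartheta\sin\iota,-\cos\vartheta\sin\iota,\cos\iota)$. This gives \eqref{jcomp}. If $\Gamma=W=0$, then $i=\iota$ and $R_1(i)R_3(\pi)R_1(i)=R_3(\pi)$, so $R=\mathrm{Id}$.

We have $\theta'(Rz)=\theta'(z)+\chi R\kk\cdot\Omega$, where
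\[
\Omega=\kk\,d\kappa+n\,di+P\,d\vartheta+n'\,d\iota+R\kk\;d(sW/\chi-\kappa)
\]
is the angular velocity of $R$. Here the nodes $n,n'$ satisfy $n\perp\kk$ and $n'\perp R\kk$. Also $j\cdot(P\times dP)=j\cdot(\kk\,d\kappa+n\,di)$. Since $\Lambda j+\chi R\kk=G\kk$ and $R\kk\cdot P=s$, the left side of \eqref{form2} is
\[
\theta'(z)+G\,d\kappa-\chi s\,d(W/\chi)+\chi\,d(sW/\chi)-\chi\,d\kappa ,
\]
which is the right side.
\end{proof}

\begin{remark}
This is the first link of the chain of frames of \cite[Ch.~2]{Pin}, attached to an arbitrary host and followed by an explicit canonical change. The quantities $G,\chi,\chi s,\vartheta$ are called $\chi_0,\chi_1,\Theta_1,\vartheta_1$ there. The set $\Gamma=W=0$ is the set $(\chi_0-\chi_1,\vartheta_1)=(0,\pi)$ which is removed from the domain in \cite{Pin}. The frames are regular on it because none of them involves the direction of $j$.
\end{remark}

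\section{The perihelia chart and the splitting of a body}

Let $H'$ be the energy of the host, and $T$ the tide at the mass $m$. Taylor's formula gives
\begin{equation}\label{ham}
H=\frac{|p|^2}{2\mu}-\frac{\mu m}{r}+H'+V,\qquad V=-\frac\mu2\,x\cdot Tx+O(r^3).
\end{equation}
The function $V$ depends only on the positions, and is analytic at $x=0$.

\subsection{Two kinds of host and two charts}

We use two kinds of host. Both have canonical variables $(y,\varphi)$ near $y=0$ in which $\chi=\chi_0+y_1$.

A \emph{Kolmogorov host} is a neighbourhood of a Kolmogorov torus with effective tide at the mass $m$. After three steps of Birkhoff normalization we may assume that
\[
H'=h(y)+O(|y|^5),\qquad \partial h(0)=\omega,\qquad \det\partial^2h(0)\ne0 .
\]
The generating functions do not depend on $\varphi_1$, so $\chi=\chi_0+y_1$ still holds. The \emph{host mean} is the mean over $\varphi$.

A \emph{Kepler host} consists of two bodies near an ellipse of eccentricity in $(0,1)$, described in Delaunay variables. Here $\varphi_1$ is the longitude of the pericentre, $\varphi_2$ is the mean anomaly, and $H'=h(y_2)$ with $h'(0)\,h''(0)\neq0$. The \emph{host mean} is the mean over $\varphi_2$.

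We now take the pair small, by setting
\[
\Lambda=\eps L,\qquad \Gamma=\eps\gamma,\qquad W=\eps w,\qquad y=\eps\eta ,
\]
with $L$ near $1$ and $s,w,\gamma$ small. By \eqref{jcomp}, the vector $j$ is analytic at $\eps=0$. At $\eps=0$, for any fixed $y$, we have $R=\mathrm{Id}$ and
\begin{equation}\label{limit}
P\cdot\kk=s,\qquad j=\frac1L\Big(-w\sqrt{1-s^2},\ \frac{\gamma}{\sqrt{1-s^2}},\ 0\Big).
\end{equation}
Put $a_0=(\mu^2m)^{-1}$ and $c=(\mu^3m^2)^{-1}$. With $P,j,e$ given by \eqref{limit}, define
\[
V_2=-\frac\mu2\,X\cdot T(\eps\eta,\varphi)X,\qquad X=a_0L^2\big((\cos u-e)P+\sin u\;j\times P\big).
\]
It remains to choose $p_0$. We do so in two ways.

\smallskip\noindent\emph{Case {\rm(O)}, the ordinary chart.} The host is of either kind and $\gamma\ne0$. We take $p_0=\mu^2m/\Lambda$, and use the mean anomaly $\ell=u-e\sin u$ as a variable.

\smallskip\noindent\emph{Case {\rm(R)}, the regularizing chart.} The host is a Kolmogorov host. We fix the energy $E=h(0)-(2c\eps^2)^{-1}$, which is negative for small $\eps$, and take
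\[
p_0=\sqrt{2\mu(h(y)-E)} .
\]
We give the state $z$ the coordinates $(y,\ \varphi-ae\sin u\;\partial_yp_0)$, and we put $\ell=u$.

\begin{lemma}\label{lem:model}
Where $\rho>0$, both charts pull the symplectic form of $\cM_N$ back to
\[
\eps\,(dL\wedge d\ell+d\eta\wedge d\varphi+dw\wedge ds+d\gamma\wedge d\kappa).
\]
In case {\rm(O)}, the function $\cH=c\eps^2H$ has the form
\begin{equation}\label{HO}
\cH=-\frac1{2L^2}+c\eps^2h(\eps\eta)+c\eps^6\big(V_2+O(\eps)\big).
\end{equation}
In case {\rm(R)}, the motions of energy $E$ correspond to the motions of
\begin{equation}\label{HR}
\cH=L-L_0+c\eps^6\big(\rho V_2|_{L=1}+O(\eps)\big),\qquad L_0=\big(1+2c\eps^2(h(\eps\eta)-h(0))\big)^{-1/2},
\end{equation}
on $\Sigma=\{\cH=0\}$. Here $\cH-L$ does not depend on $L$, and $dt/du$ is $r$ times a positive analytic function.

In both cases $\cH$ is real-analytic in all variables, including $\eps$ at $0$, and in case {\rm(R)} also at $\rho=0$. It is invariant under the simultaneous translation of $\kappa$ and $\varphi_1$. For a Kepler host, the term $O(\eps)$ is $\eps$ times an analytic function which depends on $\eta$ only through $\eps\eta$.
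\end{lemma}

\begin{proof}
Add \eqref{form1} and \eqref{form2}, and work modulo closed forms. In case (O),
\[
\Lambda\,du-ae\sin u\,dp_0=\Lambda\,du+e\sin u\,d\Lambda\equiv\Lambda\,d\ell .
\]
In case (R), the shift of $\varphi$ cancels the term $-ae\sin u\,dp_0$. This gives the symplectic form. In particular, the charts are local diffeomorphisms where $\rho>0$.

In case (O) we have $a=\eps^2a_0L^2$, and the Kepler energy is $-(2c\eps^2L^2)^{-1}$. Also $V=\eps^4(V_2+O(\eps))$ and $H'-h=O(\eps^5)$. This gives \eqref{HO}. For a Kepler host $H'=h$, and $\eta$ enters $V$ only through $y$.

In case (R) we have $p_0=\mu^2m/(\eps L_0)$ and $a=\eps^2a_0LL_0$. The shift of $\varphi$ is $O(\eps^3)$. By Lemma~\ref{lem:kepler},
\begin{align*}
r(H-E)&=\frac{\Lambda p_0}{\mu}-\mu m+r\,(V+H'-h)\\
&=\frac{\mu m}{L_0}\Big(L-L_0+c\eps^2LL_0^2\,\rho\,(V+H'-h)\Big).
\end{align*}
The last expression is analytic also at $\rho=0$. It has a unique, simple zero in $L$, which is $1+O(\eps^3)$. Subtracting this zero from $L$ gives \eqref{HR}. So $r(H-E)$ is $\cH$ times a positive analytic function. This gives the correspondence of motions and the statement on $dt/du$.

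Finally, the translation of $\kappa$ and $\varphi_1$ is generated by $G=\chi_0+\eps(\eta_1+\gamma)$, so it leaves $H$ and $r$ unchanged.
\end{proof}

In case (R) the collision set is $\{u=w=\gamma=0\}$. It has codimension three in $\Sigma$.

\subsection{The averaged tide}

The following computation is proved in Appendix~\ref{app:A}. The function $F$ is the quadrupolar Hamiltonian of Lidov, Kozai and Harrington \cite{Lid,Koz,Har}. It is a limiting form of the expression in \cite[Lemma 3.2]{Pin}.

\begin{lemma}\label{lem:tide}
The host mean of $T$ is $\tau(y)\,\mathrm{diag}(1,1,-2)$, with $\tau(0)\neq0$. For a Kepler host and fixed $y_2$, $\tau$ is proportional to $\chi^{-3}$. The host mean of $\frac1{2\pi}\int_\T\rho V_2\,du$ is
\[
\tfrac34\mu a_0^2\,\tau(\eps\eta)\,L^4\big(F(s,w/L,\gamma/L)-\tfrac53\big),
\]
where
\begin{equation}\label{F}
F(s,w,\gamma)=5s^2+w^2(1-s^2)(2-5s^2)+\gamma^2\,\frac{1-4s^2}{1-s^2}.
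\end{equation}
For small $\gamma$, the point $s=w=0$ is an elliptic equilibrium of $F$. In the action-angle variables $(J,\psi)$ around it, $F$ becomes a function $F^*(J,\gamma)$, analytic at the origin, with
\begin{equation}\label{Fstar}
F^*=2\sqrt{10}\,J-\tfrac72J^2+\gamma^2+O\big((|J|+|\gamma|)^3\big).
\end{equation}
\end{lemma}

From now on we replace $(w,s)$ by the action-angle variables $(J,\psi)$ of $F(s,w/L,\gamma/L)$. In case (R) we take $L=1$ in this definition. To keep the change symplectic, we shift $\kappa$, and in case (O) also $\ell$, by functions of $\psi$ and the actions. This affects neither the means nor the symmetry in Lemma~\ref{lem:model}. We write
\[
I=(L,\eta,J,\gamma),\qquad \theta=(\ell,\varphi,\psi,\kappa)\in\T^d,\qquad d=3N-4 .
\]

\section{Kolmogorov tori through collisions}

We state a normal form and deduce the theorems from it. The proofs of the normal form and of \eqref{law} are in Section~\ref{sec:proofs}.

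\subsection{A normal form for the split system}

Fix $I_0=(1,0,J_0,\gamma_0)$, with $J_0>0$ and $(J_0,\gamma_0)$ close to the origin. In case (R) take $\gamma_0=0$. In case (O) take $\gamma_0\ne0$, take $J_0$ small compared with $\gamma_0^2$, and require $\nabla F^*(J_0,\gamma_0)$ to be Diophantine. This is possible because $\nabla F^*$ is a local diffeomorphism, by \eqref{Fstar}.

In case (R), let $w_0(\psi)$ be the value of $w$ at $(J,\gamma)=(J_0,0)$.

\begin{proposition}\label{prop:nf}
For every $Q$ there is $\varsigma>0$ such that, for small $\eps>0$, there is a real-analytic symplectic map $\Phi=\mathrm{id}+O(\eps)$ on the complex domain
\[
\cD=\{|I-I_0|<\eps^{1/2},\ |\mathrm{Im}\,\theta|<\varsigma\}
\]
with $\cH\circ\Phi=h_*(I)+O(\eps^Q)$, and the following holds.
\begin{enumerate}
\item $\Phi$ preserves $\eta_1+\gamma$. In case {\rm(R)} it preserves $u$, and $h_*-L$ does not depend on $L$.
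\item The Hessian of $h_*$ in case {\rm(O)}, and that of $\exp h_*$ in case {\rm(R)}, is $O(1)$ on $\cD$, and its inverse is $O(\eps^{-8})$.
\item In case {\rm(R)},
\[
\gamma\circ\Phi=\gamma+\eps^3\zeta(\varphi,\psi,\kappa)+O(\eps^{7/2}),
\]
where $\zeta$ is analytic and independent of $\eps$. There is a simple zero $\psi_0$ of $w_0$ such that $\zeta(\cdot,\psi_0,\cdot)$ is not constant.
\end{enumerate}
\end{proposition}

\subsection{A KAM theorem and proof of Theorems A and B}

We use the classical KAM theorem in the following form.

\begin{theorem}\label{KAM}
For each $d\ge2$ there is $\mathsf a>0$, and for each $\varsigma>0$ there is $\delta_0>0$, with the following property. Let $0<\delta<\delta_0$. Let $h$ be real-analytic on the complex ball $|I-I_*|<\delta$, with
\[
|\partial h|,\ \|\partial^2h\|,\ \|(\partial^2h)^{-1}\|\le\delta^{-1}.
\]
Let $f$ be real-analytic on the product of this ball with $\{|\mathrm{Im}\,\theta|<\varsigma\}$, with supremum norm $\|f\|\le\delta^{2\mathsf a}$.

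Then there are a compact set $\cA\subset\R^d$ of Diophantine vectors, of positive measure, and a Lipschitz map
\[
(\omega,\theta)\in\cA\times\T^d\mapsto\big(I_\omega+\alpha_\omega(\theta),\ \theta+\beta_\omega(\theta)\big),\qquad |I_\omega-I_*|<\delta/2,
\]
whose image has positive measure. For each $\omega$ this map is a real-analytic Lagrangian embedding, which conjugates the linear flow of frequency $\omega$ to the flow of $h+f$. On $|\mathrm{Im}\,\theta|<\varsigma/2$ one has $|\alpha_\omega|+|\beta_\omega|\le\delta^{-\mathsf a}\|f\|$.
\end{theorem}

This records only that the usual smallness conditions are polynomial in the data. See \cite[Theorem A]{CK} for individual tori, with explicit constants. See \cite{Poe}, or \cite[\S4.3]{Pin} with one scale, for the Lipschitz dependence and the measure. One applies these results on a concentric ball, of radius a power of $\delta$, on which $\partial h$ is invertible, and takes a higher power of $\delta$ as the Diophantine constant.

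We shall take $\delta=\eps^9$. Since $\mathsf a$ depends only on $d$, choosing $Q$ large makes $\alpha_\omega$ and $\beta_\omega$ as high a power of $\eps$ as we wish.

\begin{proposition}\label{prop:split}
If the host is a Kolmogorov host or a Kepler host, then the $N$-body problem has a Kolmogorov torus on which the tide at body $1$ is effective.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{KAM} to $\cH\circ\Phi$ in case (O), with $I_*=I_0$, and choose one of the tori. After an integer linear canonical change, we may assume that the first action is $I_1=\eta_1+\gamma=(G-\chi_0)/\eps$.

The integral $I_1$ is constant on the torus, since the flow there is minimal. The torus is Lagrangian, so the flow of $I_1$ preserves it. This flow commutes with the minimal linear flow, and hence it translates the parameter $\theta$. As $\beta_\omega$ is periodic, it is the translation of $\theta_1$, and $\partial_{\theta_1}\beta_\omega=0$.

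Consider the map
\[
(y,\varphi)\mapsto\big(I_\omega+\alpha_\omega(\varphi)+(\mathrm{Id}+\partial\beta_\omega(\varphi))^{-\mathsf T}y,\ \ \varphi+\beta_\omega(\varphi)\big).
\]
It is symplectic because the torus is Lagrangian. It turns $I_1$ into $y_1$ plus a constant, and the Hamiltonian into $\omega\cdot y+O(|y|^2)$ plus a constant. By Cauchy's estimates, the Hessian in $y$ at $y=0$ differs from $\partial^2h_*(I_\omega)$ by an arbitrarily high power of $\eps$. So its mean is invertible, by Proposition~\ref{prop:nf}(2). Undoing the scalings gives Definition~\ref{def:torus}.

By \eqref{limit} and the choice of $J_0$, the vector $j$ is almost vertical on this torus. Since $x\perp j$, we may assume that $|x\cdot\kk|\le r/2$. The tide at body $1$ is
\[
m_2\,r^{-5}(3xx^{\mathsf T}-r^2\mathrm{Id})+O(1),\qquad r=O(\eps^2).
\]
Its entry $T_{33}$ is at most $-m_2/(4r^3)+O(1)<0$. The two eigenvalues of its horizontal block differ by at least $9m_2/(4r^3)-O(1)>0$. So the tide is effective.
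\end{proof}

\begin{proof}[Proof of Theorem B]
We work in case (R). By Proposition~\ref{prop:nf}(3) and Sard's theorem, there is $\hat\gamma$ such that $-\hat\gamma$ is a regular value attained by $\zeta(\cdot,\psi_0,\cdot)$. Then
\[
g_0(\varphi,\psi,\kappa)=\big(w_0(\psi),\ \hat\gamma+\zeta(\varphi,\psi,\kappa)\big)
\]
has a zero at which its differential has rank two.

Apply Theorem~\ref{KAM} to $\exp(\cH\circ\Phi)$, with $I_*=I_0+(0,0,0,\eps^3\hat\gamma)$, and transport the tori by $\Phi$. Since $\cH$ is constant on each of them, they are invariant tori of $\cH$, with proportional frequencies. On each torus $\dot u$ is constant, so $u-\theta_1$ is constant. The section $\{u=0\}$ of the torus is therefore parametrized by the other angles $\theta'\in\T^{d-1}$. Its return map is the translation by
\[
\sigma=2\pi(\omega_2,\dots,\omega_d)/\omega_1 .
\]

Let $g_\omega(\theta')$ be the value of $(w,\eps^{-3}\gamma)$ on this section. By Proposition~\ref{prop:nf}(3), $g_\omega\to g_0$ as $\eps\to0$, uniformly in $\omega$ and on a fixed complex strip. The convergence therefore holds in $C^1$. Fix $\eps$ small. Then every $g_\omega$ has a zero, that is, \emph{every torus meets the collision set}.

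The equations of motion of \eqref{HR} do not contain $L$. So forgetting $L$ maps all motions of $\cH$ to motions on $\Sigma$. Let $\widehat\cK$ be the union of the tori, and let $\cK_0\subset\Sigma$ be the set of points over which $\widehat\cK$ has a fibre of positive length. It is invariant, and it has positive measure by Fubini's theorem. The collision set has codimension three in $\Sigma$, so the orbits which meet it form a null set. Remove them from $\cK_0$.

The remaining orbits are collision-free motions of energy $E$, by Lemma~\ref{lem:model}. The physical duration of a revolution of $u$ lies between two positive constants, so they are defined for all $t$. The host stays near its torus and $r=O(\eps^2)$, which gives (i). The positions are analytic functions on the torus, which gives (iii). Every half-orbit is dense in its torus, on which $r$ has minimum zero and is not identically zero. This gives (ii). The backward orbit of a collision point is also dense in the torus, which gives (iv).

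The chart is a local diffeomorphism off the collision set. So we have a set of positive measure in $\cM_N\cap\{H=E\}$. Let $\cK$ be the union of its images under the rotations and the scalings $x_i(t)\mapsto b^2x_i(t/b^3)$, $b>0$. As $E<0$, it has positive measure in each negative energy level, and in the phase space. The law \eqref{law} is proved in Section~\ref{sec:rate}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Start from a Kepler host with masses $m_1+\dots+m_{N-1}$ and $m_N$. Use Proposition~\ref{prop:split} to split the first mass into $m_1+\dots+m_{N-2}$ and $m_{N-1}$, and repeat, always splitting the first mass. After $N-3\ge1$ steps we have a Kolmogorov torus for the masses $m_1+m_2,m_3,\dots,m_N$, with effective tide at the first body. Theorem~B applies to it.
\end{proof}

\section{Proofs}\label{sec:proofs}

We prove Proposition~\ref{prop:nf} by three applications of the averaging Lemma~\ref{lem:av}, whose notation we use. The map $\Phi$ will be $\Phi_1\circ\Phi_2\circ\Phi_3$. Each step leaves a remainder $O_{2Q}$, which is $O(\eps^Q)$ on $\cD$. The later steps preserve the order of this remainder, so we do not write it.

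\subsection{Normalization of the fast angles}

Let $h_0(L,\eta,\eps)$ be the sum of the first two terms of \eqref{HO} or \eqref{HR}. In both cases $\partial_Lh_0=1+O_1$ and $\partial_\eta h_0=c\eps^3(\partial h(0)+O(\eps))$.

First average over $\ell$, with $b=6$ and $b'=0$. We get $\Phi_1=\mathrm{id}+O(\eps^6)$ and the Hamiltonian
\[
h_0+c\eps^6\big(\overline V_2+O(\eps)\big),\qquad \overline V_2=\frac1{2\pi}\int_\T\rho V_2\,du ,
\]
which does not depend on $\ell$. In case (O) we have used $d\ell=\rho\,du$. In case (R), $L$ is set equal to $1$ in $\overline V_2$.

Next average over $\varphi$ for a Kolmogorov host, or over $\varphi_2$ for a Kepler host, with $b=6$ and $b'=3$. The frequency is $c\omega$ or $ch'(0)$. We get $\Phi_2=\mathrm{id}+O(\eps^3)$. By Lemma~\ref{lem:tide}, the new Hamiltonian is $h_1+O(\eps^7)$, where
\begin{equation}\label{h1}
h_1=h_0+c_1\eps^6\,\tau(\eps\eta)\,L^4\big(F^*(J/L,\gamma/L)-\tfrac53\big),\qquad c_1=\tfrac34c\mu a_0^2 .
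\end{equation}
Again $L=1$ in the last term in case (R).

\subsection{Secular normalization}

Both steps preserve the invariance under the simultaneous translation of $\kappa$ and $\varphi_1$.

For a Kolmogorov host, the term $O(\eps^7)$ does not depend on $\varphi_1$. Hence it does not depend on $\kappa$, and $\psi$ is the only angle left. This matters in case (R), where $\partial_\gamma F^*(J_0,0)=0$ and an average over $\kappa$ would not be possible. We average over $\psi$, with $b=7$ and $b'=6$. The frequency is $c_1\tau(0)\,\partial_JF^*(J_0,\gamma_0)\ne0$.

For a Kepler host, the angles left are $\psi,\kappa,\varphi_1$. We average over $(\psi,\kappa)$, again with $b=7$ and $b'=6$. The frequency $c_1\tau(0)\nabla F^*(J_0,\gamma_0)$ is Diophantine, and $\partial_{\eta_1}h_1=O(\eps^7)$. The result does not depend on $\kappa$, and hence not on $\varphi_1$.

In both cases we get $\Phi_3=\mathrm{id}+O(\eps)$ and an integrable Hamiltonian
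\begin{equation}\label{hstar}
h_*=h_1+\eps^7h_2(I,\eps),
\end{equation}
with $h_2$ analytic. For a Kepler host, $h_2$ depends on $\eta$ only through $\eps\eta$.

The generating functions are invariant under the translation of $\kappa$ and $\varphi_1$. In case (R) they do not depend on $L$. This proves item (1) of Proposition~\ref{prop:nf}. Item (2) is checked in Appendix~\ref{app:B}.

\subsection{The oscillation of the angular momentum}

We prove item (3). The map $\Phi_1$ changes $\gamma$ by $O(\eps^6)$. The map $\Phi_3$ preserves $\gamma$, since its generating functions do not depend on $\kappa$. The generating functions of $\Phi_2$ are $\eps^3S_q$, with $S_q=O_q$. Hence
\[
\gamma\circ\Phi_2=\gamma-\eps^3\partial_\kappa S_0+\eps^3O_1 .
\]
This gives the expansion in item (3), with $\zeta=-\partial_\kappa S_0$ evaluated at $I=I_0$ and $\eps=0$. The mean of $\overline V_2$ over $\varphi$ does not depend on $\kappa$, so the equation for $S_0$ gives
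\begin{equation}\label{zeta}
\omega\cdot\partial_\varphi\zeta=-\partial_\kappa\overline V_2 .
\end{equation}

For $\gamma=0$, the closed curve $J=J_0$ crosses $w=0$ at a point $\psi_0$ with $s=s_0$, where $0<|s_0|<1/2$. There $\partial_sF=10s_0\ne0$, so $\psi_0$ is a simple zero of $w_0$. At this point $j=0$ and $e=1$. By \eqref{means} below,
\[
\overline V_2=-\tfrac54\mu a_0^2\;P\cdot T(0,\varphi)P .
\]
The vector $P$ has height $s_0$, and its longitude $l$ is $\kappa$ plus a constant. Up to a term independent of $l$, the quantity $P\cdot TP$ equals
\[
(1-s_0^2)\big(\tfrac12(T_{11}-T_{22})\cos2l+T_{12}\sin2l\big)+2s_0\sqrt{1-s_0^2}\,\big(T_{13}\cos l+T_{23}\sin l\big).
\]
This is constant in $l$ only if $T$ is invariant under the rotations about $\kk$. Since the tide is effective, the right side of \eqref{zeta} is not identically zero at $\psi=\psi_0$. So $\zeta(\cdot,\psi_0,\cdot)$ is not constant. This completes the proof of Proposition~\ref{prop:nf}.\qed

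\subsection{The rate of approach}\label{sec:rate}

We prove \eqref{law} by the second-moment method of metric number theory. We keep the notation of the proof of Theorem~B. Now $\eps$ is fixed, and constants may depend on it. The symbol $\asymp$ means that the ratio of the two sides lies between two positive constants.

Let $t_n$ be the time of the $n$-th passage through $u=0$, and let $D_n$ be the value of $w^2+\eps^{-6}\gamma^2$ at that time. Then $t_n\asymp n$. For $|u|\le\pi$ we have $r\asymp u^2+|j|^2$, and $|j|^2\asymp w^2+\gamma^2$ by \eqref{jcomp}. Along the motion $j$ is Lipschitz in $u$. So the minimum of $r$ during the $n$-th revolution is $\asymp D_n$.

It is therefore enough to prove the following. \emph{For a positive non-increasing sequence $\lambda_n$, the inequality $D_n\le\lambda_n$ holds infinitely often for almost no motion if $\sum\lambda_n<\infty$, and for almost every motion if $\sum\lambda_n=\infty$.} Indeed, \eqref{law} follows on applying this to $l\lambda(n/l)$ and to $\lambda(ln)/l$, for all integers $l\geq1$. These families of sequences also absorb the scalings used to define $\cK$.

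\smallskip\noindent\emph{The convergent case.} The return map to $\Sigma\cap\{u=0\}$ preserves the Liouville measure. In the bounded region which contains our tori, the set $\{w^2+\eps^{-6}\gamma^2\le\lambda_n\}$ has measure $O(\lambda_n)$. The claim follows from the Borel--Cantelli lemma.

\smallskip\noindent\emph{The divergent case.} We may assume that the $\lambda_n$ are small. For fixed $\omega$, consider the set of $\theta'$ such that $|g_\omega(\theta'+n\sigma)|^2\le\lambda_n$ infinitely often. Since $\lambda_n$ is non-increasing, this set is mapped into itself by the ergodic translation by $\sigma$. So it is null or of full measure. Let $\cA'$ be the set of $\omega$ for which it is null. Suppose, for a contradiction, that $\cA'$ has positive measure.

The maps $g_\omega$ are $C^1$-close to $g_0$, which has a zero of rank two. So we can split $\theta'=(\theta^\flat,\theta^\sharp)$, with $\theta^\flat\in\T^2$, and choose a box $U$ around that zero with the following property. On each slice $\theta^\sharp=\mathrm{const}$ of $U$, each $g_\omega$ is bi-Lipschitz with uniform constants, and its image contains a fixed disc centred at $0$.

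For $v$ in this disc, let $\Theta_\omega(v,\theta^\sharp)$ be the point of the slice where $g_\omega=v$. It is Lipschitz in $\omega$, because $g_\omega$ is. Define
\begin{gather*}
A_n(\omega)=\{\theta'\in U:\ |g_\omega(\theta')|^2\le\lambda_n\},\\
E_n=\{(\omega,\theta')\in\cA'\times\T^{d-1}:\ \theta'+n\sigma\in A_n(\omega)\}.
\end{gather*}
Then $|E_n|\asymp\lambda_n$. Changing variables from $\theta'+n\sigma$ to $(v,\theta^\sharp)$ gives
\begin{equation}\label{pair}
|E_n\cap E_{n+l}|\le C\int_{|v|^2\le\lambda_n}\int\big|\{\omega\in\cA':\ \Theta_\omega(v,\theta^\sharp)+l\sigma\in A_{n+l}(\omega)\}\big|\,d\theta^\sharp\,dv .
\end{equation}

Fix $v$, $\theta^\sharp$, and all the components of $\omega$ except the two, $\omega^\flat$, which correspond to $\theta^\flat$. As $\omega^\flat$ varies, the point $\Theta_\omega+l\sigma$ moves in a plane of the universal cover, and it visits $O(l^2)$ translates of $U$. If $\omega$ and $\tilde\omega$ give points in the same translate, the corresponding values of $g_\omega$ and $g_{\tilde\omega}$ differ by at least $(l/C-C)|\omega-\tilde\omega|$.

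So, for $l$ larger than some $l_0$, each translate contributes a set of $\omega^\flat$ of diameter $O(\lambda_{n+l}^{1/2}/l)$. The total area is $O(\lambda_{n+l})$. By \eqref{pair}, $|E_n\cap E_{n+l}|\le C\lambda_n\lambda_{n+l}$ for $l>l_0$. For $l\le l_0$ we use the bound $|E_n|$. Thus
\[
\sum_{n,n'\le M}|E_n\cap E_{n'}|\le C\Big(\sum_{n\le M}|E_n|\Big)^2+C\sum_{n\le M}|E_n| .
\]
By the Kochen--Stone lemma \cite{KS}, the set $\limsup E_n$ has positive measure. This contradicts the definition of $\cA'$.

So the exceptional motions form a null subset of $\cA\times\T^d$. Its Lipschitz image in $\widehat\cK$ is null. Being exceptional does not depend on $L$, so by the definition of $\cK_0$ the exceptional motions are null in $\cK_0$ as well. This completes the proof of Theorem~B.\qed

\appendix

\section{Proof of Lemma \ref{lem:tide}}\label{app:A}

The matrix $T$ is symmetric and traceless. For a Kolmogorov host, the mean over $\varphi_1$ is a mean over the rotations about $\kk$. This gives the form $\tau\,\mathrm{diag}(1,1,-2)$, and $\tau(0)\ne0$ because the tide is effective.

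For a Kepler host, let $r',f',a',e'$ be the distance, true anomaly, semi-major axis and eccentricity. Since $d\varphi_2=r'^2\,df'/(a'^2\sqrt{1-e'^2})$, the mean of $r'^{-3}\exp(2\mathrm if')$ vanishes, and the mean of $r'^{-3}$ is $a'^{-3}(1-e'^2)^{-3/2}$. This gives the same form, with $\tau$ a positive multiple of $\chi^{-3}$ for fixed $y_2$.

With respect to $\rho\,du/2\pi$, the means of $(\cos u-e)^2$, $\sin^2u$ and $(\cos u-e)\sin u$ are
\begin{equation}\label{means}
\tfrac12(1+4e^2)=\tfrac12(5-4|j|^2),\qquad \tfrac12,\qquad 0 .
\end{equation}
By \eqref{limit}, for $L=1$,
\[
|j|^2=w^2(1-s^2)+\frac{\gamma^2}{1-s^2},\qquad \big((j\times P)\cdot\kk\big)^2=w^2(1-s^2)^2 .
\]
So the mean of $\big(|X|^2-3(X\cdot\kk)^2\big)/a_0^2$ is
\[
\tfrac52-\tfrac32|j|^2-\tfrac32\big((5-4|j|^2)s^2+w^2(1-s^2)^2\big)=\tfrac52-\tfrac32F .
\]
Multiplying by $-\mu\tau a_0^2/2$ gives the stated formula for $L=1$. The dependence on $L$ is read from \eqref{limit} and the definition of $X$.

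Expanding \eqref{F},
\[
F=\gamma^2+(5-3\gamma^2)s^2+2w^2-7s^2w^2-3\gamma^2s^4+O\big((|s|+|w|)^6\big).
\]
So the origin is elliptic, with frequency $2\sqrt{2(5-3\gamma^2)}$. In one degree of freedom the Hamiltonian is an analytic function of the action and the parameters at such a point. There are no cubic terms. At $\gamma=0$ the coefficient of $J^2$ therefore comes from the mean of $-7s^2w^2$ along the linearized motion, which is $-\frac72J^2$. This gives \eqref{Fstar}.\qed

\section{Checking the non-degeneracy condition}\label{app:B}

We prove item (2) of Proposition~\ref{prop:nf}, using \eqref{h1} and \eqref{hstar}. Let $\Delta$ be the diagonal matrix with entry $1$ for $L$, entries $\eps^{-2}$ for $\eta$, and entries $\eps^{-3}$ for $J$ and $\gamma$. For a Kepler host, change the entry for $\eta_1$ to $\eps^{-4}$.

\smallskip\noindent\emph{Case {\rm(O)}, Kolmogorov host.} The second derivatives of $h_*-h_0$ are $O(\eps^6)$. So, uniformly on $\cD$, the matrix $\Delta\,\partial^2h_*\,\Delta$ tends to the block diagonal matrix with blocks
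\[
-3,\qquad c\,\partial^2h(0),\qquad c_1\tau(0)\,\partial^2F^*(J_0,\gamma_0).
\]
By \eqref{Fstar}, $\partial^2F^*(0,0)=\mathrm{diag}(-7,2)$. So the limit is invertible.

\smallskip\noindent\emph{Case {\rm(O)}, Kepler host.} Now $h_0$ does not depend on $\eta_1$, and each derivative of $h_*-h_0$ in $\eta$ gains a factor $\eps$. The limit is again block diagonal. Its blocks are $-3$, $\;ch''(0)$, and a non-zero multiple of the Hessian of $\chi^{-3}(F^*-\frac53)$ with respect to $(J,\gamma,\chi)$. At $J=\gamma=0$ this Hessian is
\[
\chi^{-3}\begin{pmatrix}-7&0&-6\sqrt{10}/\chi\\ 0&2&0\\ -6\sqrt{10}/\chi&0&-20/\chi^2\end{pmatrix},
\]
with determinant $-440\,\chi^{-11}$. So it is invertible for $(J_0,\gamma_0)$ near the origin.

\smallskip\noindent\emph{Case {\rm(R)}.} Here $h_*=L+\tilde h(\eta,J,\gamma)$, and $-\partial_\eta^2L_0=c\eps^4(\partial^2h(0)+O(\eps))$. The first computation applies to $\tilde h$, with the block $-3$ omitted. Moreover,
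\[
\partial^2\exp h_*=\exp(h_*)\;B^{\mathsf T}\begin{pmatrix}1&0\\0&\partial^2\tilde h\end{pmatrix}B,\qquad B=\begin{pmatrix}1&\partial\tilde h\\0&\mathrm{Id}\end{pmatrix},
\]
and $B$, $B^{-1}$ are bounded.

In each case the Hessian is bounded, and its inverse is $O(\|\Delta\|^2)=O(\eps^{-8})$.\qed

\section{A result from perturbation theory}

All functions here are real-analytic in a complex neighbourhood of $\{I=I_0,\ \eps=0\}\times\T^d$, which may shrink finitely many times. We write $f=O_q$ if
\[
|f|\le C\big(|I-I_0|+|\eps|^{1/2}\big)^q .
\]
Thus $\eps=O_2$, a derivative in $\theta$ preserves the order, and a derivative in $I$ lowers it by at most one.

Split the angles as $\theta=(\theta^-,\theta^0,\theta^+)$, and the actions accordingly. The groups $\theta^\pm$ may be empty. Let $\langle\cdot\rangle$ be the mean over $\theta^0$. A non-zero scalar counts as a Diophantine vector.

\begin{lemma}\label{lem:av}
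Let $\cH=h(I,\eps)+\eps^bf$, with $f$ independent of $\theta^-$. Suppose that, for an integer $0\le b'<b$ and a Diophantine vector $\varpi$,
\[
\partial_{I^0}h=\eps^{b'}(\varpi+O_1),\qquad \partial_{I^+}h=\eps^{b'}O_1 .
\]
Then for every $M$ there is a symplectic map $\Phi=\mathrm{id}+O(\eps^{b-b'})$ such that
\[
\cH\circ\Phi=h+\eps^b\big(\langle f\rangle+\eps f_1\big)+O_M ,
\]
with $f_1$ independent of $\theta^-$ and $\theta^0$. The map $\Phi$ is a product of time-one maps of Hamiltonians $\eps^{b-b'}S_q$, $0\le q<M$. Here $S_q=O_q$ is independent of $\theta^-$, and $\varpi\cdot\partial_{\theta^0}S_0=f-\langle f\rangle$.

Each of the following properties passes to $f_1$ and the $S_q$, if it holds for $f$, $\eps^{-b'}\partial_{I^0}h$ and $\eps^{-b'}\partial_{I^+}h$:
\begin{enumerate}
\item[(a)] invariance under a given group of translations of the angles;
\item[(b)] independence of a given action;
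\item[(c)] analytic dependence on given actions $\eta$ only through $\eps\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that, after $q$ steps, the Hamiltonian is $h+\eps^b(n_q+r_q)$. Here $n_q-\langle f\rangle$ is divisible by $\eps$ and independent of $\theta^0$, while $r_q=O_q$ has zero mean, and neither depends on $\theta^-$. For $q=0$ take $n_0=\langle f\rangle$.

Let $S_q$ be the solution of $\varpi\cdot\partial_{\theta^0}S_q=r_q$ with zero mean. It is analytic and $O_q$, because $\varpi$ is Diophantine. Put $S=\eps^{b-b'}S_q$, let $\Phi^t$ be its flow, and write $\{\cdot,S\}$ for the derivative along $\Phi^t$. Then
\[
\{h,S\}=-\partial_Ih\cdot\partial_\theta S=-\eps^b(r_q+r'),
\]
where $r'=O_{q+1}$ has zero mean. The new Hamiltonian is
\[
h+\eps^b(n_q-r')+\int_0^1\big\{\eps^b(n_q+r_q)+(1-t)\{h,S\},\,S\big\}\circ\Phi^t\,dt .
\]
The integral is $\eps^{b+1}O_{\max(q-1,0)}$, and hence it is $\eps^bO_{q+1}$. Divide it by $\eps^b$. Add its mean, which is divisible by $\eps$, to $n_q$. The rest, together with $-r'$, is $r_{q+1}$. This completes the induction.

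The operations used are sums, products, Poisson brackets, composition with $\Phi^t$, and multiplication of Fourier coefficients by constants. Each of them preserves (a), (b) and (c).
\end{proof}

\end{document}
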